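\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Rea}{\operatorname{Re}}

\title{Large data scattering for the 2D cubic Schr\"odinger equation with a generic time periodic potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study the cubic nonlinear Schr\"odinger equation in the plane with a smooth potential that is localized in space and periodic in time. We prove that, for a generic such potential, every finite energy solution scatters to a free wave. The data are arbitrary in the defocusing case, and have any mass below that of the Townes soliton in the focusing case. Nothing is assumed about the depth or the spectrum of the well. In particular, the center manifold of a static well is destroyed by arbitrarily small periodic perturbations, and no other trapped state, small or large, takes its place. The proof rests on a regularity estimate for the part of a solution that fails to disperse.
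\end{abstract}

\section{Introduction}

We investigate the large time behavior of the cubic nonlinear Schr\"odinger equation (NLS) in two space dimensions (2-d) with a localized, time periodic potential:
\begin{eqnarray}
i\partial_t u&=&[-\Delta+V(t,x)]u+\gamma|u|^2u,\qquad t\in\R,\ x\in\R^2,\label{eq:u}\\
u(0,x)&=&u_0(x),\label{eq:ic}
\end{eqnarray}
where $\gamma\ne0$ is real. In optics, $t$ is the distance along a wave guide and (\ref{eq:u}) models a guide with a periodic corrugation. For a Bose--Einstein condensate it models a modulated trap of finite depth. In both cases one wants to know how much of the wave remains in the well.

If $V$ is static and $-\Delta+V$ has a negative eigenvalue, part of the wave can remain forever, because the equation has a family of nonlinear bound states, the center manifold. Kirr and Zarnescu \cite{kz1} proved that this family attracts all small, localized solutions, provided there is only one eigenvalue and zero is a regular point of the spectrum. See also \cite{miz,kz2}, and \cite{sw1,pw} for higher dimensions. At the end of \cite{kz1} they asked whether this stability survives time dependent perturbations. They noted that the method which gives a negative answer in 3-d \cite{ckp} breaks down in 2-d.

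We answer this question for periodic perturbations of the potential, and we do so for large solutions as well as small ones. For a dense $G_\delta$ set of smooth, localized, periodic potentials, \emph{every} $H^1$ solution scatters to a free wave if $\gamma>0$. If $\gamma<0$ the same holds below the mass of the Townes soliton, which is the scattering threshold for $V=0$. The well may be arbitrarily deep, and its time average may have any number of eigenvalues and any behavior at zero energy. No symmetry is imposed. The precise statements, which include an explicit family of such potentials, are in Section \ref{se:result}.

For the linear equation, the decay of bound states under periodic forcing is known as ionization. It has been proved for small forcing under a Fermi golden rule condition \cite{ya,sw2,kw}, and for forcing of any size in special models \cite{cclr,bct}. It can fail for exceptional forcing \cite{cclr}. The closest nonlinear result we know is that of Cuccagna, Kirr and Pelinovsky \cite{ckp}. It concerns small data in 3-d, one eigenvalue and a periodic coefficient $\gamma(t)$, and it assumes a golden rule condition. Random time dependence is treated in 3-d in \cite{bs}, and in \cite{fxz} for a small noise and no well.

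Less is known about large solutions in the presence of a well. Nakanishi \cite{na2} classified the radial solutions of small mass below the excited states in 3-d. Tao \cite{tao} constructed a compact attractor for the radial defocusing equation in dimensions $d\ge11$. Soffer and Wu \cite{swu} split solutions into a free wave and a weakly localized part. The last two results do not identify the part that stays behind. For $V=0$, scattering for (\ref{eq:u}) is the theorem of Dodson \cite{do1,do2}, which we use.

The difficulty is that a large solution need not be close to any known state, so there is nothing to linearize around and no golden rule to compute. We suppose instead that the time integral $\LL$ of the mass near the well diverges, and we measure all quantities relative to $\LL$. The energy grows at most linearly in $\LL$, so the momentum carried to infinity is $O(\LL^{1/2})$. Relative to $\LL$, the solution therefore does not radiate. We deduce that on average it is smoother than the potential, with bounds that depend on the solution only through its mass. On the other hand, a weak travelling wave $\cos(Nx_1-N^2t)$ in the potential ejects a beam at frequency $N$. The rest of the equation is too smooth to cancel this beam, and we reach a contradiction.

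Several ingredients have known origins. Time dependent Morawetz weights were used by Nakanishi \cite{na1}, and growing weights for non-radiating solutions by Tao \cite{tao}. Lemma \ref{le:agmon} is a time dependent form of Agmon's principle that solutions without flux obey better estimates \cite{ag}. Bounding a forced equation by applying Dodson's theorem on many subintervals is done in \cite{fx}. The travelling wave is the Bragg output coupler of optics.

In the next section we reduce scattering to the finiteness of $\LL$. In Section \ref{se:result} we state and prove the main theorems, relying on estimates that are established in Section \ref{se:est}. Section \ref{se:concl} discusses what remains open.

\bigskip
\noindent{\bf Notations:} $\jx=(1+|x|^2)^{1/2}$, $D=-i\nabla$ and $F(u)=\gamma|u|^2u$.

$\|\cdot\|$ is the norm of $L^2(\R^2)$ and $\langle f,g\rangle=\int\bar fg\,dx$. We write $L^qL^p$ for $L^q_tL^p_x$, and $L^p_{t,x}(I)$ for $L^p(I\times\R^2)$. Also $I_n=[n,n+1]$.

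$M_c=\infty$ if $\gamma>0$, and $M_c=\|Q\|^2/|\gamma|$ if $\gamma<0$. Here $Q$ is the Townes soliton, the positive radial $H^1$ solution of $\Delta Q+Q^3=Q$.

$|V|_k=\max_{|\beta|\le k}\sup_{t,x}\jx^6|\partial_x^\beta V(t,x)|$.

Dyadic numbers are $1,2,4,\dots$. The multiplier $P_{\le\lambda}$ has symbol $\phi(\xi/\lambda)$, where $\phi$ is smooth, real and radial, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. We put $P_{>\lambda}=1-P_{\le\lambda}$ and $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$. For $\lambda\ge1$ these operators are uniformly bounded on $L^p$ with any fixed weight $\jx^\beta$, and Bernstein's inequalities hold with such weights. In particular
\[
\|\jx^\beta P_{>\lambda}f\|_{L^p}\le C\lambda^{-k}\|\jx^\beta\nabla^kf\|_{L^p},\qquad
\|\jx^\beta\nabla P_\lambda f\|\simeq\lambda\|\jx^\beta P_\lambda f\|.
\]

\section{Preliminaries. The local mass.}\label{se:prelim}

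Periodicity plays no role until the very last step. We work under the following hypothesis.

\medskip
\noindent{\bf (H)} $V\in C^1(\R\times\R^2)$ is real, $|V|_1<\infty$ and $\sup_{t,x}\jx^4|\partial_tV|<\infty$.

\medskip
Fix $M<M_c$ and $u_0\in H^1$ with $\|u_0\|^2\le M$. Unless stated otherwise, $C$ and $c$ denote positive constants that depend only on $\gamma$, $M$ and an upper bound for $|V|_1$. Constants $C_u$ may depend on $u_0$ and $V$ in any way, but not on time. Further dependence is shown by subscripts.

By the standard theory \cite{caz}, (\ref{eq:u})--(\ref{eq:ic}) has a unique local solution $u\in C_tH^1$, with $u,\nabla u\in L^4_{t,x}$ on compact intervals. The mass $\|u\|^2$ is conserved, and
\[
\frac{d}{dt}\int\Big(|\nabla u|^2+V|u|^2+\frac\gamma2|u|^4\Big)dx=\int\partial_tV\,|u|^2dx .
\]
Define the integrated local mass
\[
\LL(I)=\int_I\|\jx^{-2}u(t)\|^2dt\le M|I|,\qquad \LL(T)=\LL([0,T]).
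\]
Since $M<M_c$, the sharp Gagliardo--Nirenberg inequality \cite{we} shows that the energy controls $\|\nabla u\|^2$. Hence the solution is global, and
\begin{equation}\label{eq:energy}
\|\nabla u(t)\|^2\le C_u(1+\LL(t)),\qquad t\ge0.
\end{equation}

If $i\partial_tf+\Delta f=G$ and $a(t,x)$ is real, the Morawetz identity reads
\begin{align}
\frac d{dt}\Ima\int\bar f\,\nabla a\cdot\nabla f
={}&\int\Big(2\nabla^2a(\nabla f,\nabla\bar f)-\frac12\Delta^2a\,|f|^2+\Ima\bar f\,\nabla\partial_ta\cdot\nabla f\Big)\nonumber\\
&+\Rea\int\bar G\,(2\nabla a\cdot\nabla f+f\Delta a).\label{eq:mor}
\end{align}
For $f=u$ the last line equals $\int(\frac\gamma2\Delta a\,|u|^4-\nabla a\cdot\nabla V|u|^2)$. In that case the identity is valid whenever $\nabla\partial_ta$ and the $x$ derivatives of $a$ of orders $1$ to $4$ are bounded.

We need the following estimates for the free group:
\begin{gather}
\|e^{it\Delta}f\|_{L^4_{t,x}}+\sup_x\|e^{it\Delta}f(x)\|_{L^2_t}+\|\jx^{-1}|D|^{1/2}e^{it\Delta}f\|_{L^2_{t,x}}\le C\|f\|,\label{eq:free1}\\
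\|e^{it\Delta}f\|_{L^4L^\infty}\le C\||D|^{1/2}f\|.\label{eq:free2}
\end{gather}
The first and third bounds in (\ref{eq:free1}) are the Strichartz and local smoothing estimates \cite{caz,kpv}. The second is Plancherel's theorem in $\tau=|\xi|^2$, since $d\xi=\frac12d\tau\,d\theta$. For (\ref{eq:free2}), polar coordinates and van der Corput's lemma show that the kernel of $|D|^{-1}e^{it\Delta}$ is $O(|t|^{-1/2})$. The $TT^*$ argument and fractional integration in $t$ then apply.

Let $\mathcal Dg(t)=\int_{t_0}^te^{i(t-s)\Delta}g(s)ds$ and
\[
\|f\|_Z=\||D|^{1/2}f\|_{L^\infty L^2}+\||D|^{1/2}f\|_{L^4_{t,x}}+\|f\|_{L^4L^\infty}.
\]
Note that $\jx^{-2}\in L^2$. Duality and the Christ--Kiselev lemma \cite{ck} give, on any interval containing $t_0$,
\begin{align}
\|\mathcal Dg\|_{L^\infty L^2}+\|\mathcal Dg\|_{L^4_{t,x}}&\le C\min\big\{\|g\|_{L^1L^2},\ \|g\|_{L^{4/3}_{t,x}},\ \|\jx^2g\|_{L^2_{t,x}}\big\},\label{eq:duh1}\\
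\sup_x\|\mathcal Dg(\cdot,x)\|_{L^2_t}&\le C\|g\|_{L^{4/3}_{t,x}},\label{eq:duh2}\\
\|\mathcal Dg\|_Z&\le C\min\big\{\|\jx g\|_{L^2_{t,x}},\ \||D|^{1/2}g\|_{L^{4/3}_{t,x}}\big\}.\label{eq:duh3}
\end{align}

The one deep result that we quote is Dodson's theorem \cite{do1,do2}, in the uniform form provided by the reduction in \cite{tvz}. \emph{If $v_0\in L^2(\R^2)$ and $\|v_0\|^2\le M<M_c$, then the solution of $i\partial_tv+\Delta v=F(v)$ with data $v_0$ is global, and $\|v\|_{L^4_{t,x}(\R)}\le C(\gamma,M)$.} It extends to forced equations as follows.

\begin{lemma}\label{le:forced}
Let $I$ be a compact interval. Suppose $y\in C(I,L^2)\cap L^4_{t,x}(I)$ satisfies $\|y(t)\|^2\le M$ and $i\partial_ty+\Delta y=F(y)+g_1+g_2+g_3$. Then
\[
\|y\|_{L^4_{t,x}}^4\le C\Big(1+\|g_1\|_{L^1L^2}+\|g_2\|_{L^{4/3}_{t,x}}^{4/3}+\|\jx^2g_3\|_{L^2_{t,x}}^2\Big).
\]
\end{lemma}

\noindent{\bf Proof.} By subdividing $I$, it suffices to prove $\|y\|_{L^4_{t,x}}\le C$ when the three norms are at most a small $\eta=\eta(\gamma,M)$. Let $v$ solve the unforced equation and agree with $y$ at the left end of $I$. Split $I$ into at most $C$ consecutive pieces on which the $L^4_{t,x}$ norm of $v$ is at most a small $\eta_0=\eta_0(\gamma)$. Let $d_i$ be the $L^4_{t,x}$ norm of $y-v$ on the $i$-th piece. By (\ref{eq:duh1}),
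\[
d_i\le C\eta+C_\gamma\sum_{l\le i}(\eta_0^2d_l+d_l^3).
\]
Induction and a continuity argument give $d_i\le C2^i\eta$ if $\eta$ is small. $\Box$

\medskip
The local mass controls all the other norms that we need.

\begin{lemma}\label{le:L}
Assume (H). For all compact intervals $I$, all $T>0$, all $R\ge1$ and almost every $x$:
\begin{align*}
\text{(i)}&\quad\|u\|^4_{L^4_{t,x}(I)}\le C(1+\LL(I))\le C(1+|I|);\\
\text{(ii)}&\quad\int_0^T|u(t,x)|^2dt\le C\log^2(2+|x|)\,(1+\LL(T));\\
\text{(iii)}&\quad\int_0^T\!\!\int_{|x|\le R}|\nabla u|^2\le C\log^2(2+R)\,(1+\LL(T))+C_uR\,(1+\LL(T))^{1/2}.
\end{align*}
\end{lemma}

\noindent{\bf Proof.} {\it (i)} is Lemma \ref{le:forced} with $g_3=Vu$.

{\it (ii)} It suffices to bound the integral over an interval $I=[t_0,t_1]$ with $\LL(I)\le1$ by $C\log^2(2+|x|)$. On $I$ write $u=u_1+u_2$, where $u_2=-i\mathcal Dg$ and $g=\mathbf 1_IVu$. By (i), (\ref{eq:free1}) and (\ref{eq:duh2}), we have $\sup_x\|u_1(\cdot,x)\|_{L^2(I)}\le C$.

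For $\Ima z>0$, the resolvent $(-\Delta-z)^{-1}$ has kernel $\mathcal R_z(|x-x'|)$, where
\[
\mathcal R_z(r)=\frac i4H^{(1)}_0(\sqrt z\,r)=\frac1{2\pi}\log^+\frac1{|z|^{1/2}r}+O(1)
\]
uniformly in $z$ and $r$. Therefore $|\mathcal R_z(r)-\mathcal R_z(r')|\le C+|\log r|+|\log r'|$. Take the Laplace transform in time, and use Cauchy--Schwarz in space and Plancherel's theorem. For $|x'|\le1$ we get
\[
\|u_2(\cdot,x)-u_2(\cdot,x')\|_{L^2(I)}\le C\log(2+|x|)\,\|\jx^2g\|_{L^2_{t,x}}\le C\log(2+|x|).
\]
So $\|u(\cdot,x)\|_{L^2(I)}\le\|u(\cdot,x')\|_{L^2(I)}+C\log(2+|x|)$. Averaging over $|x'|\le1$ gives the claim.

{\it (iii)} Integrate (\ref{eq:mor}) over $[0,T]$ with $a=R^2\langle x/R\rangle$. This weight satisfies
\[
\nabla^2a\ge\langle x/R\rangle^{-3},\quad|\nabla a|\le\min\{|x|,R\},\quad|\Delta a|\le2,\quad|\Delta^2a|\le CR^{-2}\langle x/R\rangle^{-3}.
\]
The boundary terms are bounded by (\ref{eq:energy}), the quartic term by (i), the term with $\Delta^2a$ by (ii), and the term with $\nabla V$ by $C\LL(T)$. $\Box$

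\medskip
Put $\|f\|_X^2=\|\jx^{-3/2}f\|^2+\|\jx^{-1}\nabla f\|^2$. Integrating (ii), and summing (iii) over dyadic $R$, we obtain
\begin{equation}\label{eq:X}
\int_0^T\|u\|_X^2dt\le C_*(1+\LL(T))+C_u(1+\LL(T))^{1/2},
\end{equation}
where $C_*$ depends only on $\gamma$, $M$ and a bound for $|V|_1$.

\begin{corollary}\label{co:scatter}
If $\LL(\infty)<\infty$, then $u\in L^4_{t,x}([0,\infty))$ and $e^{-it\Delta}u(t)$ converges in $H^1$ as $t\to\infty$.
\end{corollary}

\noindent{\bf Proof.} The first claim is Lemma \ref{le:L}(i). By (\ref{eq:X}), $\jx^2Vu$ and $\jx^2\nabla(Vu)$ belong to $L^2_{t,x}([0,\infty))$. Split $[0,\infty)$ into finitely many intervals on which the $L^4_{t,x}$ norm of $u$ is small. Applying (\ref{eq:duh1}) on each of them gives $\nabla u\in L^4_{t,x}([0,\infty))$. So $F(u)$ and $\nabla F(u)$ are in $L^{4/3}_{t,x}$. By (\ref{eq:duh1}) again, $e^{-it\Delta}u(t)$ is Cauchy in $H^1$. $\Box$

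\section{Main Result. The escape from the well.}\label{se:result}

Let $\mathcal V$ be the space of real $V\in C^\infty(\R\times\R^2)$ that are $2\pi$-periodic in $t$ and for which all the seminorms
\[
\mathsf p_m(V)=\max_{j+|\beta|\le m}\sup_{t,x}\jx^m|\partial_t^j\partial_x^\beta V|
\]
are finite. It is a Fr\'echet space. Any other period reduces to $2\pi$ by scaling, which preserves the mass.

\begin{theorem}\label{th:main}
There is a dense $G_\delta$ set $\mathcal G\subset\mathcal V$ with the following property. Let $V\in\mathcal G$, and let $u_0\in H^1(\R^2)$ satisfy $\|u_0\|^2<M_c$, which is no restriction if $\gamma>0$. Then the solution of (\ref{eq:u})--(\ref{eq:ic}) obeys
\[
\int_\R\int_{\R^2}\big(|u|^4+\jx^{-4}|u|^2\big)\,dx\,dt<\infty,
\]
and there are $u_\pm\in H^1$ such that
\[
\lim_{t\to\pm\infty}\|u(t)-e^{it\Delta}u_\pm\|_{H^1}=0.
\]
For each $M<M_c$, these conclusions hold for all $H^1$ data with $\|u_0\|^2\le M$ on an open and dense set of potentials.
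\end{theorem}

In particular, every static Schwartz well is a limit in $\mathcal V$ of potentials that admit no nonzero periodic, quasi-periodic or otherwise localized $H^1$ solution of mass below $M_c$. Some condition on $V$ is necessary, since static wells belong to $\mathcal V$ and have bound states.

The open sets in the theorem can be described. Fix a sequence of real functions $\chi_1,\chi_2,\dots\in C_c^\infty(\R^2)$ such that the only locally integrable function orthogonal to all of them is zero. The rational translates and dilates of one bump function will do. For positive integers $J,k,N$ put
\begin{equation}\label{eq:W}
W(t,x)=N^{-k}\sum_{j=1}^J\chi_j(x)\cos(jNx_1-j^2N^2t).
\end{equation}

\begin{theorem}\label{th:explicit}
Let $M<M_c$, $B>0$ and $k\ge2$. There are integers $J$ and $N_0$, depending only on $\gamma,M,B,k$, such that the following holds. Let $V^0$ satisfy (H) and $|V^0|_{k+1}\le B$. Let $N\ge N_0$ and $V=V^0+W$. Then $\LL(\infty)<\infty$ for every $u_0\in H^1$ with $\|u_0\|^2\le M$.
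\end{theorem}

\noindent{\bf Proof of Theorem \ref{th:main}.} Fix $M<M_c$, $V^0\in\mathcal V$ and $m\ge1$. Apply Theorem \ref{th:explicit} with $k=2m+1$ and $B=|V^0|_{k+1}+1$. For $N\ge N_0$, the set
\[
\{V\in\mathcal V:\ |V-W|_{k+1}<B\}
\]
is open and contains $V^0+W$. By Corollary \ref{co:scatter}, for its elements all solutions of mass at most $M$ satisfy the conclusions in forward time. Moreover, $\mathsf p_m(W)=O(N^{-1})$ as $N\to\infty$. So the conclusions in forward time hold on an open dense set.

The function $\bar u(-t)$ solves the equation with potential $V(-t,x)$, and time reversal is a homeomorphism of $\mathcal V$. Hence the conclusions hold in both time directions on an open dense set $\mathcal G_M$. Let $\mathcal G$ be the intersection of the sets $\mathcal G_M$ along a sequence $M\uparrow M_c$, and apply Baire's theorem. $\Box$

\medskip
It remains to prove Theorem \ref{th:explicit}. We first introduce the averages in which the argument takes place. Suppose that $\LL(T)\to\infty$. For a function $f(t,x)$, which may also depend on a dyadic parameter $R$, define
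\begin{align*}
[f]^2&=\limsup_{R\to\infty}\ \limsup_{T\to\infty}\ \frac1{\LL(T)}\int_0^T\|f(t)\|^2dt,\\
[f]_*^2&=\limsup_{R\to\infty}\ \limsup_{T\to\infty}\ \frac1{\LL(T)}\sum_{n=0}^{T-1}\Big(\int_{I_n}\|f(t)\|\,dt\Big)^2,
\end{align*}
where $T$ runs through the integers. For functions of $t$ alone, replace $\|\cdot\|$ by the absolute value. Both quantities satisfy the triangle inequality. We have $[f]_*\le[f]$ and $[\jx^{-2}u]=1$. Since $\LL(T+1)\le\LL(T)+M$, extending the integral or the sum by one unit of time changes nothing.

Fix $\zeta\in C_c^\infty(\{|x|<2\})$ with $0\le\zeta\le1$ and $\zeta=1$ for $|x|\le1$. Put
\begin{equation}\label{eq:y}
\zeta_R=\zeta(x/R),\qquad y=\zeta_Ru,\qquad G=(i\partial_t+\Delta-V)y.
\end{equation}
Theorem \ref{th:reg} of the next section states that, for all dyadic $\lambda\ge16$,
\begin{equation}\label{eq:reg}
[\jx^{-1/4}P_{>\lambda}y]+[\jx^{3/4}P_\lambda G]_*\le C\lambda^{-k-1},
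\end{equation}
where $C$ depends only on $\gamma,M,k$ and a bound for $|V|_k$. The gain of one derivative over the potential is what allows us to isolate the effect of $W$.

\medskip
\noindent{\bf Proof of Theorem \ref{th:explicit}.} Fix a real Schwartz function $\psi$ on $\R$ with $\psi(0)=1$ and $\hat\psi$ supported in $[-1,1]$. It is analytic, hence nonzero almost everywhere. So the functionals
\[
\ell_j(f)=\int\chi_j(x)\psi(x_2)f(x)\,dx
\]
vanish simultaneously only for $f=0$.

\smallskip
\noindent{\it The choice of $J$.} Let $C_*$ be the constant in (\ref{eq:X}) for $|V|_1\le B+1$. There is $J$ such that, whenever $\|f\|_X<\infty$,
\begin{equation}\label{eq:ehr}
\|\jx^{-2}f\|^2\le\frac1{2C_*}\|f\|_X^2+J\sum_{j=1}^J|\ell_j(f)|^2.
\end{equation}
Otherwise there would be a sequence $f_J$, bounded in $X$, with $\|\jx^{-2}f_J\|=1$ and $\ell_j(f_J)\to0$ for every $j$. By Rellich's theorem a subsequence of $\jx^{-2}f_J$ would converge in $L^2$. This would produce a nonzero function annihilated by all the $\ell_j$.

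Fix this $J$. For large $N$ we have $|V|_1\le B+1$, because $k\ge2$. Also $|V|_k$ is bounded independently of $N$. In the rest of this proof, constants depend only on $\gamma,M,B,k$.

Suppose that $\LL(\infty)=\infty$ for some solution of mass at most $M$. Put $q_j(t)=\ell_j(u(t))$. By (\ref{eq:X}) and (\ref{eq:ehr}),
\begin{equation}\label{eq:lower}
\frac12\le J\sum_{j=1}^J[q_j]^2.
\end{equation}
We will show that $[q_j]\le CN^{-1/12}$ for each $j\le J$. This contradicts (\ref{eq:lower}) when $N$ is large.

\smallskip
\noindent{\it The equation for the beam.} Fix $j\le J$, let $K=jN$, and define
\[
\Phi(x)=e^{iKx_1}\psi(x_1/N)\psi(x_2),\qquad p(t)=e^{iK^2t}\langle\Phi,y(t)\rangle.
\]
The Fourier transform of $\Phi$ is supported within distance $2$ of $(K,0)$. Since $K/N\le J$, direct computation gives
\begin{equation}\label{eq:Phi}
\|\jx^{1/4}\Phi\|+\|\jx^{1/4}(\Delta+K^2)\Phi\|\le CN^{3/4},\qquad\|\jx^{-3/4}\Phi\|\le C.
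\end{equation}
By (\ref{eq:y}),
\begin{equation}\label{eq:p}
i\dot p=e^{iK^2t}\Big(-\langle(\Delta+K^2)\Phi,y\rangle+\langle\Phi,V^0y\rangle+\langle\Phi,G\rangle+\langle\Phi,Wy\rangle\Big).
\end{equation}
We estimate the four terms in turn. Let $\mu$ be dyadic with $K/32<\mu\le K/16$.

In $p$ and in the first term we may replace $y$ by $P_{>\mu}y$. So (\ref{eq:reg}) and (\ref{eq:Phi}) give
\begin{equation}\label{eq:psmall}
[p]+[\langle(\Delta+K^2)\Phi,y\rangle]\le CN^{-k-1/4}.
\end{equation}

For the second term, note that $\Phi$ is orthogonal to $(P_{\le\mu}V^0)(P_{\le\mu}y)$. Hence
\begin{align*}
|\langle\Phi,V^0y\rangle|&\le|\langle\Phi,V^0P_{>\mu}y\rangle|+|\langle\Phi,(P_{>\mu}V^0)P_{\le\mu}y\rangle|\\
&\le C\|\jx^{-1/4}P_{>\mu}y\|+C\mu^{-k-1}|V^0|_{k+1}\|\jx^{-2}u\|.
\end{align*}
Thus $[\langle\Phi,V^0y\rangle]\le CN^{-k-1}$.

The third term is the sum of $\langle\Phi,P_\lambda G\rangle$ over the dyadic $\lambda\in[K/4,4K]$. By (\ref{eq:reg}) and (\ref{eq:Phi}), $[\langle\Phi,G\rangle]_*\le CN^{-k-1}$.

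For the last term, take $R$ so large that $y=u$ on the supports of $\chi_1,\dots,\chi_J$. Write each cosine in (\ref{eq:W}) as a sum of two exponentials. The term containing $e^{i(Kx_1-K^2t)}$ contributes to the right side of (\ref{eq:p})
\[
\frac12N^{-k}\int\psi(x_1/N)\psi(x_2)\chi_j\,u\,dx=\frac12N^{-k}\Big(q_j+O(N^{-1}\|u\|_X)\Big).
\]
Every other term carries a factor $e^{ilNx_1}$ with $l$ a nonzero integer. One integration by parts bounds it by $CN^{-k-1}\|u\|_X$.

Collecting these estimates and using (\ref{eq:X}), we find
\begin{equation}\label{eq:beam}
q_j=2iN^k\dot p+g,\qquad[g]_*\le CN^{-1/4}.
\end{equation}

\smallskip
\noindent{\it Averaging in time.} Test (\ref{eq:u}) against $\chi_j(x)\psi(x_2)$. H\"older's inequality and Lemma \ref{le:L}(i) give
\[
\int_{I_n}|\dot q_j|\,dt\le C\Big(1+\|u\|^2_{L^4_{t,x}(I_n)}\Big)\LL(I_n)^{1/2}\le C\LL(I_n)^{1/2}.
\]
So $[\dot q_j]_*\le C$. For $0<h\le1$, compare $q_j(t)$ with its mean over $[t,t+h]$ and use (\ref{eq:beam}):
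\[
|q_j(t)|\le\int_t^{t+h}|\dot q_j|+\frac{2N^k}{h}\big(|p(t)|+|p(t+h)|\big)+\frac1h\int_t^{t+h}|g|.
\]
For any function $f$ of time,
\[
\int_{I_n}\Big(\int_t^{t+h}|f|\Big)^2dt\le h\Big(\int_n^{n+2}|f|\Big)^2.
\]
Together with (\ref{eq:psmall}), this yields $[q_j]\le Ch^{1/2}+Ch^{-1}N^{-1/4}$. The choice $h=N^{-1/6}$ gives $[q_j]\le CN^{-1/12}$, as required. $\Box$

\section{Estimates for Solutions That Do Not Scatter}\label{se:est}

The goal of this section is (\ref{eq:reg}). The potential is any function satisfying (H), and the special form (\ref{eq:W}) is not used.

The first step is a pointwise bound. It depends on the solution only through its mass, and it holds outside a set of times that is negligible compared with $\LL$. For dyadic $r\ge2$ let
\[
A_r=\{r\le|x|\le2r\},\qquad A_r^*=\{r/2\le|x|\le4r\},
\]
and let $A_1=\{|x|\le2\}$ and $A_1^*=\{|x|\le4\}$.

\begin{theorem}\label{th:point}
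For every dyadic $r$ and every $T\ge1$, the inequality
\begin{equation}\label{eq:point}
\|u\|_{L^4(I_n;L^\infty(A_r))}\le Cr^{-1/2}
\end{equation}
holds for all integers $0\le n<T$, with at most $C_{u,r}(1+\LL(T))^{1/2}$ exceptions. The constant $C$ is independent of $r$.
\end{theorem}

We will use the scaling $u\mapsto\sigma u(\sigma^2t,\sigma x)$, $\sigma\ge1$. It preserves the mass and the space-time integrals of $|u|^4$ and $|\nabla u|^2$. It replaces $V$ by $\sigma^2V(\sigma^2t,\sigma x)$, which is bounded on $|x|\ge1/2$ uniformly in $\sigma$.

The following lemma lets us ignore the sign of $\gamma$ in the Morawetz identity.

\begin{lemma}\label{le:ext}
For every $\eta>0$, $\sigma\ge1$ and compact interval $I$,
\[
\int_I\int_{|x|\ge\sigma}|u|^4\le\eta\int_I\int_{\sigma/2\le|x|\le\sigma}|\nabla u|^2+C_\eta(1+\sigma^{-2}|I|).
\]
\end{lemma}

\noindent{\bf Proof.} After scaling and subdividing $I$, we may assume that $\sigma=1$ and $|I|\le1$. Let $\Gamma$ be the gradient integral on the right. By the Gagliardo--Nirenberg inequality on the annulus $1/2\le|x|\le1$, the integral of $|u|^4$ over $I$ and this annulus is at most $C(1+\Gamma)$. Cut the annulus into $\kappa$ rings of equal width. One of them carries at most $C(1+\Gamma)/\kappa$ of that integral.

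Let $\theta$ be a smooth function that increases from $0$ to $1$ across this ring, with $|\nabla\theta|\le C\kappa$ and $|\Delta\theta|\le C\kappa^2$. Then $\theta u$ satisfies the equation of Lemma \ref{le:forced} with $g_3=0$ and
\[
g_1=\theta Vu+2\nabla\theta\cdot\nabla u+u\Delta\theta,\qquad g_2=(\theta-\theta^3)F(u).
\]
Hence
\[
\|\theta u\|^4_{L^4_{t,x}(I)}\le C\big(\kappa^2+\kappa\Gamma^{1/2}+(1+\Gamma)/\kappa\big)\le C(\kappa^3+\Gamma/\kappa).
\]
Take $\kappa\ge C/\eta$. $\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{th:point}.} Let $C_1$ be a large constant, independent of $r$, to be chosen below. Call $n$ \emph{exceptional} if
\begin{equation}\label{eq:bad}
\int_n^{n+r^2}\!\!\int_{A_r^*}|\nabla u|^2>C_1.
\end{equation}
We first count the exceptional $n$, and then prove (\ref{eq:point}) for the others.

\smallskip
\noindent{\it A moving Morawetz weight.} Let $\rho(t)\ge1$ be such that $\rho^2$ is Lipschitz with constant $1$. Write $s=\jx$ and put
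\[
b=(s^6+\rho^6)^{1/6},\qquad m(t)=\Ima\int\bar u\,\nabla b\cdot\nabla u.
\]
We have
\[
b_s=s^5b^{-5},\qquad b_{ss}=5s^4\rho^6b^{-11},\qquad b_{s\rho}=-5s^5\rho^5b^{-11},
\]
\[
\nabla^2b=b_{ss}\,\nabla s\otimes\nabla s+s^4b^{-5}(\mathrm{Id}-\nabla s\otimes\nabla s).
\]
Consequently
\[
\nabla^2b\ge s^4\rho^6b^{-11},\qquad0\le\Delta b\le7\rho^{-5}\min\{s,\rho\}^4,\qquad|\nabla b|\le\min\{1,s^5\rho^{-5}\}.
\]
Also $|\Delta^2b|\le C\rho^{-3}$, because $b/\rho=((\rho^{-2}+|x/\rho|^2)^3+1)^{1/6}$ has uniformly bounded fourth derivatives in the variable $x/\rho$. Finally, since $|\dot\rho|\le1/(2\rho)$,
\[
|\nabla\partial_tb|\,|u|\,|\nabla u|\le s^4\rho^6b^{-11}|\nabla u|^2+C\rho^{-3}|u|^2.
\]
Inserting these bounds in (\ref{eq:mor}), we get
\begin{equation}\label{eq:mdot}
\dot m\ge\frac{c}{\rho^5}\int_{s\le10\rho}s^4|\nabla u|^2-\frac C{\rho^3}-\frac C{\rho^5}\int\min\{s,\rho\}^4|u|^4.
\end{equation}

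Consider an interval $I=[t_0,t_1]$ with $|I|\le\rho_0^2/2$, where $\rho_0=\rho(t_0)$. On $I$ we have $\rho_0^2/2\le\rho^2\le3\rho_0^2/2$, and
\[
\min\{s,\rho\}^4\le C\Big(1+\sum_{\sigma\le\rho_0}\sigma^4\mathbf 1_{|x|\ge\sigma}\Big),
\]
where the sum is over dyadic $\sigma$. Apply Lemma \ref{le:L}(i) to the first term and Lemma \ref{le:ext} to the others. The integral over $I$ of the last term in (\ref{eq:mdot}) is then bounded in absolute value by
\[
C\eta\int_I\frac1{\rho^5}\int_{s\le10\rho}s^4|\nabla u|^2+\frac{C_\eta}{\rho_0}.
\]
We fix a small $\eta$ and conclude that
\begin{equation}\label{eq:mI}
m(t_1)-m(t_0)\ge c\int_I\frac1{\rho^5}\int_{s\le10\rho}s^4|\nabla u|^2-\frac C{\rho_0}.
\end{equation}

\smallskip
\noindent{\it Counting the exceptions.} Let $0\le n_1<\dots<n_\nu<T$ be exceptional, with $n_{i+1}\ge n_i+r^2$. Let $\mathcal B$ be the union of the intervals $[n_i,n_i+r^2]$. Put $t_*=n_\nu+r^2$ and
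\[
\rho(t)=\big(r^2+\operatorname{dist}(t,\mathcal B)\big)^{1/2}.
\]
Then $\int_{n_1}^{t_*}\rho^{-3}dt\le5\nu/r$. Cut $[n_1,t_*]$ into consecutive intervals of the form $[t,t+\rho(t)^2/2]$, the last one possibly shorter, and add the inequalities (\ref{eq:mI}). The negative terms sum to at most
\[
C\int_{n_1}^{t_*}\rho^{-3}dt+\frac Cr\le\frac{C\nu}r.
\]
On $\mathcal B$ we have $\rho=r$, and on $A_r^*$ we have $r/2\le s\le5r$. So (\ref{eq:bad}) gives
\[
m(t_*)-m(n_1)\ge(cC_1-C)\frac\nu r.
\]
Choose $C_1$ so that $cC_1-C\ge1$. By (\ref{eq:energy}), the left side is at most $C_u(1+\LL(T)+Mr^2)^{1/2}$. Hence $\nu\le C_{u,r}(1+\LL(T))^{1/2}$. A greedy choice of the $n_i$ retains at least a fraction $r^{-2}$ of all the exceptional integers below $T$. This proves the bound on their number.

\smallskip
\noindent{\it The other integers.} Suppose that (\ref{eq:bad}) fails. After scaling by $r$, the interval $[n,n+r^2]$ becomes an interval $I$ of length one. The sets $A_r\subset A_r^*$ become sets $A\subset A^*$ of unit size, on which the potential is bounded. It suffices to prove that $\|u\|_{L^4(I;L^\infty(A))}\le C$ for the rescaled solution.

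Take smooth cutoffs $\theta,\tilde\theta$ supported in $A^*$, with $\theta=1$ on $A$ and $\tilde\theta=1$ on the support of $\theta$. Put $v=\theta u$ and $z=\tilde\theta u$. Then $z$ is bounded in $L^\infty L^2\cap L^2H^1$, and by interpolation
\[
\|z\|_{L^4_{t,x}(I)}+\||D|^{1/2}z\|_{L^4(I;L^2)}\le C.
\]
Moreover $\|v(t)\|_{H^1}\le C$ at some time $t\in I$, and
\[
i\partial_tv+\Delta v=\gamma|z|^2v+g,\qquad g=Vv+2\nabla\theta\cdot\nabla u+u\Delta\theta,\qquad\|\jx g\|_{L^2_{t,x}(I)}\le C.
\]
The fractional Leibniz rule \cite{go} gives, at each time,
\[
\||D|^{1/2}(|z|^2v)\|_{L^{4/3}}\le C\|z\|_{L^4}^2\||D|^{1/2}v\|_{L^4}+C\|z\|_{L^4}\||D|^{1/2}z\|\,\|v\|_{L^\infty}.
\]
By (\ref{eq:free1}), (\ref{eq:free2}) and (\ref{eq:duh3}), for any interval $I'\subset I$ and any $t_0\in I'$,
\[
\|v\|_{Z(I')}\le C\||D|^{1/2}v(t_0)\|+C+C\|z\|_{L^4_{t,x}(I')}\|v\|_{Z(I')}.
\]
The left side is finite, because $u$ is an $H^1$ solution. Split $I$ into at most $C$ intervals on which the last term can be absorbed. Iterating from the time at which $\|v\|_{H^1}\le C$, we obtain $\|v\|_{Z(I)}\le C$. $\Box$

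\medskip
We can now prove the regularity estimate. Recall the notation (\ref{eq:y}).

\begin{theorem}\label{th:reg}
Assume (H), and let $|V|_k<\infty$ for some $k\ge1$. If $\LL(\infty)=\infty$, then for all dyadic $\lambda\ge16$
\[
[\jx^{-1/4}P_{>\lambda}y]+[\jx^{3/4}P_\lambda G]_*\le C\lambda^{-k-1},
\]
where $C$ depends only on $\gamma,M,k$ and a bound for $|V|_k$.
\end{theorem}

The gain of derivatives comes from a linear inequality. Its boundary terms are bounded in time, so they disappear after division by $\LL(T)$.

\begin{lemma}\label{le:agmon}
Let $\LL(\infty)=\infty$. There is an absolute constant $\lambda_0\ge16$ such that, for $1/8\le\alpha\le1/4$ and $\lambda\ge\lambda_0$,
\[
[\jx^{-\alpha}P_\lambda y]\le C\lambda^{-1}[\jx^{1-\alpha}P_\lambda(Vy)]+C\lambda^{-1/2}[\jx^{1-\alpha}P_\lambda G]_*.
\]
\end{lemma}

\noindent{\bf Proof.} Let $f=P_\lambda y$ and $\varrho=\jx^{-\alpha}$. Then $i\partial_tf+\Delta f=G_1+G_2$, with $G_1=P_\lambda(Vy)$ and $G_2=P_\lambda G$. The function $y$ is supported in $|x|\le2R$ and bounded in $L^2$. So $f$ is a Schwartz function of $x$, with bounds that depend on $R$ and $\lambda$ but not on $t$.

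Apply (\ref{eq:mor}) to $f$ with $a=\jx^{2-2\alpha}$. This weight satisfies
\[
\nabla^2a\ge c\varrho^2,\qquad|\nabla a|+|\Delta a|\le C\jx\varrho^2,\qquad|\Delta^2a|\le C\varrho^2.
\]
Since $\|\varrho\nabla f\|\simeq\lambda\|\varrho f\|$, the term with $\Delta^2a$ can be absorbed for $\lambda\ge\lambda_0$. After dividing by $\lambda$, we get
\[
\lambda\int_0^T\|\varrho f\|^2dt\le C_{R,\lambda}+C\int_0^T\|\varrho f\|\,\|\jx\varrho(G_1+G_2)\|\,dt.
\]
The equation for $f$ also gives
\[
\Big|\frac d{dt}\|\varrho f\|^2\Big|\le C\lambda\|\varrho f\|^2+2\|\varrho f\|\,\|\varrho(G_1+G_2)\|.
\]
Therefore the quantity
\[
Y^2=\lambda\int_0^T\|\varrho f\|^2dt+\sum_{n=0}^{T-1}\sup_{t\in I_n}\|\varrho f(t)\|^2
\]
satisfies the same bound as its first term. By Cauchy--Schwarz,
\[
Y^2\le C_{R,\lambda}+CY\lambda^{-1/2}\|\jx\varrho G_1\|_{L^2_{t,x}([0,T])}+CY\Big(\sum_{n=0}^{T-1}\|\jx\varrho G_2\|^2_{L^1(I_n;L^2)}\Big)^{1/2}.
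\]
Absorb $Y$ and divide by $\LL(T)$. Then let $T\to\infty$, and afterwards $R\to\infty$. $\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{th:reg}.} Constants may now depend on $k$ and on the bound for $|V|_k$. Put
\[
\delta=\frac1{16k+8},\qquad\alpha_i=\frac18+i\delta,\qquad\beta_i(\lambda)=[\jx^{-\alpha_i}P_{>\lambda}y]\qquad(0\le i\le2k+1),
\]
so that $\alpha_{2k+1}=1/4$. We will prove by induction that, for all dyadic $\lambda$,
\begin{equation}\label{eq:ind}
\beta_i(\lambda)\le C\lambda^{-1-i/2},\qquad0\le i\le2k.
\end{equation}
Parts (ii) and (iii) of Lemma \ref{le:L} imply
\begin{equation}\label{eq:grad}
\limsup_{T\to\infty}\frac1{\LL(T)}\int_0^T\!\!\int_{|x|\le2r}\big(|\nabla u|^2+r^{-2}|u|^2\big)\le C\log^2(2+r),\qquad r\ge1.
\end{equation}
Summing over dyadic $r\le R$, we get $[\jx^{-1/8}\nabla y]\le C$. Bernstein's inequality then gives (\ref{eq:ind}) for $i=0$.

For the inductive step we estimate the sources in Lemma \ref{le:agmon}. Write
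\[
G=F(y)+e_1+e_2,\qquad e_1=2\nabla\zeta_R\cdot\nabla u+u\Delta\zeta_R,\qquad e_2=(\zeta_R-\zeta_R^3)F(u).
\]
Fix a dyadic $\lambda\ge16$ and let $\mu=\lambda/16$.

\smallskip
\noindent{\it Exceptional times.} Given $R$, call $n$ \emph{regular} if (\ref{eq:point}) holds for every dyadic $r\le R$. By Theorem \ref{th:point}, the number of other integers $0\le n<T$ is $o(\LL(T))$ as $T\to\infty$. For every $n$, Bernstein's inequality and Lemma \ref{le:L}(i) give
\[
\int_{I_n}\big(\|\jx P_\lambda F(y)\|+\|\jx P_\lambda e_2\|\big)dt\le C_{R,\lambda}\|u\|^3_{L^4_{t,x}(I_n)}\le C_{R,\lambda}.
\]
Thus only the regular $n$ contribute to the averages $[\,\cdot\,]_*$ of these two terms. For regular $n$, summing (\ref{eq:point}) over $r\le R$ yields
\begin{equation}\label{eq:coef}
\|\jx^{(1-\delta)/2}y\|_{L^4(I_n;L^\infty)}\le C,
\end{equation}
with $C$ independent of $R$.

\smallskip
\noindent{\it The cutoff errors.} Both $e_1$ and $e_2$ are supported in $A_R$. Let $\omega(t)$ be the $L^2(A_R)$ norm of $|\nabla u|+|u|/R$, and let $1/8\le\alpha\le1/4$. Then
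\[
\|\jx^{1-\alpha}P_\lambda e_1\|\le CR^{-\alpha}\omega,\qquad
\|\jx^{1-\alpha}P_\lambda e_2\|\le C\|\jx^{1-\alpha}\nabla e_2\|\le CR^{1-\alpha}\|u\|^2_{L^\infty(A_R)}\,\omega.
\]
For regular $n$, (\ref{eq:point}) with $r=R$ shows that the integral of either expression over $I_n$ is at most $CR^{-\alpha}\|\omega\|_{L^2(I_n)}$. Since $R^{-\alpha}\log R\to0$, it follows from (\ref{eq:grad}) that
\[
[\jx^{1-\alpha}P_\lambda(e_1+e_2)]_*=0.
\]

\smallskip
\noindent{\it The cubic term.} The Fourier transform of $F(P_{\le\mu}y)$ is supported in $|\xi|\le3\lambda/8$, so $P_\lambda$ annihilates this function. Moreover,
\[
|F(y)-F(P_{\le\mu}y)|\le C\big(|y|^2+|P_{\le\mu}y|^2\big)|P_{>\mu}y|.
\]
Therefore
\[
\|\jx^{1-\alpha_{i+1}}P_\lambda F(y)\|\le C\|\jx^{(1-\delta)/2}y\|_{L^\infty}^2\,\|\jx^{-\alpha_i}P_{>\mu}y\|.
\]
Integrate over a regular $I_n$, using Cauchy--Schwarz and (\ref{eq:coef}). Combining the result with the previous step, we obtain
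\begin{equation}\label{eq:G}
[\jx^{1-\alpha_{i+1}}P_\lambda G]_*\le C\beta_i(\mu),\qquad0\le i\le2k.
\end{equation}

\smallskip
\noindent{\it The potential term.} The Fourier supports show that
\[
P_\lambda(Vy)=P_\lambda(VP_{>\mu}y)+P_\lambda\big((P_{>\mu}V)P_{\le\mu}y\big).
\]
Also $|P_{>\mu}V|\le C\mu^{-k}\jx^{-6}$. Since $[\jx^{-2}y]\le1$, it follows that
\begin{equation}\label{eq:V}
[\jx P_\lambda(Vy)]\le C\beta_i(\mu)+C\lambda^{-k}.
\end{equation}

\smallskip
\noindent{\it The induction.} Suppose that (\ref{eq:ind}) holds for some $i<2k$. For $\lambda\ge\lambda_0$, Lemma \ref{le:agmon} together with (\ref{eq:G}) and (\ref{eq:V}) gives
\[
[\jx^{-\alpha_{i+1}}P_\lambda y]\le C\lambda^{-1/2}\beta_i(\lambda/16)+C\lambda^{-k-1}\le C\lambda^{-1-(i+1)/2}.
\]
Write $P_{>\lambda}=\sum_{\lambda<\lambda'\le\Lambda}P_{\lambda'}+P_{>\Lambda}$. We obtain
\[
\beta_{i+1}(\lambda)\le C\lambda^{-1-(i+1)/2}+\beta_0(\Lambda).
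\]
Letting $\Lambda\to\infty$ proves (\ref{eq:ind}) for $i+1$ and $\lambda\ge\lambda_0$. For $\lambda<\lambda_0$ it follows from $\beta_{i+1}\le\beta_0$.

The theorem now follows from (\ref{eq:ind}) and (\ref{eq:G}) with $i=2k$. $\Box$

\medskip
This establishes (\ref{eq:reg}), and completes the proofs of Theorems \ref{th:explicit} and \ref{th:main}.

\section{Conclusions.}\label{se:concl}

The bound states of a 2-d well do not survive a generic periodic perturbation, however small. The perturbed equation has no trapped solutions at all in the mass range considered, and its finite energy solutions are asymptotically free.

Theorem \ref{th:explicit} does not require $V^0$ to be periodic, and the perturbation $W$ has mean zero in time. The proof of Theorem \ref{th:main} therefore applies without change in two other spaces. One consists of all smooth potentials, periodic or not, for which the seminorms $\mathsf p_m$ are finite. The other consists of the elements of $\mathcal V$ whose time average is a prescribed well $V_0(x)$.

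We have not settled the corresponding question for a static well, namely whether the center manifold of \cite{kz1} attracts all large solutions. Theorems \ref{th:point} and \ref{th:reg} do apply in that case, and show that the trapped part of a solution is smooth on average, with bounds independent of the energy. What is missing is a mechanism that makes every time dependent trapped state radiate while leaving the bound states alone.

Our method also does not decide what happens for one prescribed perturbation, such as $W(x)\cos t$, because it relies on small components of high frequency. Finally, finite energy enters through (\ref{eq:energy}). Extending the result to all data in $L^2$ would require a replacement for that bound.

\end{document}
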